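\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\op}[1]{\mathtt{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\calE}{\mathcal{E}}

\title{In-Place Dynamic Rank and Select}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic bit vector is an array of $N$ bits that supports rank and select in addition to read and write.
We implement one in $N+1$ bits on the word RAM, with $O(\log N/\log\log N)$ expected time per operation and constant-time initialization.
All lookup tables, random bits and scratch space together take $\log^{O(1)}N$ bits.
For words of $\Theta(\log N)$ bits, the time cannot be improved with any amount of space [Fredman and Saks, STOC 1989], and the extra bit cannot be removed.
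The best earlier dynamic structure with optimal time has $N/2^{(\log N)^{1/3-o(1)}}$ bits of redundancy [Kuszmaul, Liang and Zhou, SODA 2026].
Even for static rank, the best word RAM structure with this query time needs $N^{\Omega(1)}$ extra bits [Yu, STOC 2019].
\end{abstract}

\section{Introduction}

Bit arrays that can count are the basic component of succinct trees, graphs and text indexes.
Counting is normally made fast by storing counters beside the array, and much of the work on succinct data structures aims to shrink these counters.
Katoh and Goto~\cite{KG} showed that the bookkeeping for another operation, initialization, fits inside the array itself at the price of one bit.
We ask whether the same holds for counting.

A \emph{dynamic bit vector} $\Z[0\ldots N-1]$ supports the following operations, where $v\in\{0,1\}$.
\begin{itemize}
\item $\op{read}(i)$ and $\op{write}(i,v)$: Return $\Z[i]$, and set $\Z[i]$ to $v$, respectively.
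\item $\op{rank}(i)$: Return $\Z[0]+\cdots+\Z[i-1]$.
\item $\op{select}_v(m)$: Return the position of the $m$-th occurrence of $v$, if there is one.
\item $\op{init}(v)$: Make every bit equal to $v$.
\end{itemize}

Our model is the word RAM with $w\in\Omega(\log N)$ bit words and the usual bitwise and arithmetic operations, including multiplication and division.
As in~\cite{KG}, \emph{extra bits} are the modifiable bits beyond $N$ that persist between operations.
\emph{Static values} are fixed in advance and are independent of the contents of $\Z$.
We bound their size as well, since lookup tables are the bottleneck of the best static result.

The study of succinct rank and select began with Jacobson~\cite{Jac}.
For static rank in $O(t)$ time, P\u{a}tra\c{s}cu~\cite{Pat} obtained redundancy $N/((\log N)/t)^t+\tilde O(N^{3/4})$, and P\u{a}tra\c{s}cu and Viola~\cite{PV} proved a lower bound of $N/w^{O(t)}$.
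At $t=\Theta(\log N/\log\log N)$, these bounds leave a gap between one bit and $N^{1-o(1)}$ bits.
Yu~\cite{Yu19} achieved one bit in the cell-probe model, where computation is free.
His word RAM version needs $N^{1-\delta}$ extra bits for a constant $0<\delta<1$ because of its tables.
In the dynamic case, Dietz~\cite{Dietz} obtained $O(\log N/\log\log N)$ time, and Raman, Raman and Rao~\cite{RRR} did so with $o(N)$ extra bits.

\paragraph{Our Contributions}
One extra bit suffices for the dynamic problem on the word RAM.

\begin{theorem}\label{thm:main}
There is a dynamic bit vector of length $N$ that uses one extra bit, supports $\op{read}$, $\op{write}$, $\op{rank}$ and $\op{select}$ in $O(\log N/\log\log N)$ expected time, and supports $\op{init}$ in constant worst-case time.
Its answers are always correct, and every operation takes $\log^{O(1)}N$ time and scratch space in the worst case.
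Its static values, which include all its random bits, occupy $\log^{O(1)}N$ bits and are produced in $\log^{O(1)}N$ time.
\end{theorem}

The expected bound holds for each operation of any fixed sequence, without amortization.
With everything counted, the space is $N+\log^{O(1)}N$ bits.

For $w=\log^{O(1)}N$, write and rank need $\Omega(\log N/\log\log N)$ time per operation, even with amortization, Las Vegas randomization and unlimited space~\cite{FS,PD}.
The extra bit is necessary by an argument found in~\cite{Yu19}.
Fix the static values of a structure with no extra bit.
Its memory contents then correspond bijectively to arrays.
On the all-zero array, $\op{rank}(N)$ must read the whole memory, because changing an unread bit would give another array with answer $0$.

Our starting point is Viola's observation~\cite{Viola} that a very succinct structure, run on random memory, samples the answers for a random input.
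We work in the reverse direction.
Each node of a range tree stores a \emph{seed}, from which a sampler produces the numbers of ones in its children.
Many seeds produce the same numbers, and the choice among them stores a small, randomly placed part of the array.
This is bits-back coding~\cite{FH}.
Recovering that part is slow, but few operations need it.
Two ingredients make the plan work.
The first is a sampler that produces $\log^{\Omega(1)}N$ correlated counts in constant time, uses only small tables, and has small relative error even on very unlikely outcomes.
The second is an encoding under which a write almost never changes the choice among seeds.
Where the counts are too extreme for the sampler, the array is compressible and the freed space holds ordinary counters, much as unwritten blocks hold the chains of~\cite{KG}.

We also borrow the spillover technique~\cite{Pat,Yu19}, top-down sampling of interval sums~\cite{GGN}, the splitting of a distribution into an easy bulk and a rare remainder~\cite{MMB}, and the idea of letting a random few queries be slow~\cite{Yu20}.
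Unlike the array of~\cite{KG}, ours is randomized, uses more than $O(1)$ words of scratch space, and does not read in constant time.
The exponents in $\log^{O(1)}N$ are large.

\paragraph{Recent Works}
Li, Liang, Yu and Zhou~\cite{LLYZ} dynamized P\u{a}tra\c{s}cu's trees, and we use a variant of their structure on short subarrays.
Kuszmaul, Liang and Zhou~\cite{KLZ} lowered the redundancy further and handled sparse sets.
Both measure redundancy over $\log\binom Nm$ for an array with $m$ ones.
This is a stronger benchmark for biased arrays, and we do not address it.
Domingues~\cite{Dom} gave deterministic structures for sparse sets, whose redundancy is at least linear in $m$.
Table~\ref{tab} compares the bounds for arrays of arbitrary density.

\begin{table}[t]
\centering\footnotesize
\begin{tabular}{|c|c|c|c|}\hline
Algorithms & Redundancy, including tables & Writes & Model\\\hline
P\u{a}tra\c{s}cu~\cite{Pat} & $N^{1-o(1)}$ & no & word RAM\\\hline
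Yu~\cite{Yu19} (rank only) & $N^{1-\delta}$ & no & word RAM\\\hline
Yu~\cite{Yu19} (rank only) & $1$ & no & cell probe\\\hline\hline
Raman et al.~\cite{RRR} & $o(N)$ & yes & word RAM\\\hline
Li et al.~\cite{LLYZ} & $O(N/2^{\log^{0.199}N})$ & yes & word RAM\\\hline
Kuszmaul et al.~\cite{KLZ} & $N/2^{(\log N)^{1/3-o(1)}}$ & yes & word RAM, expected time\\\hline
This paper & $1$, plus $\log^{O(1)}N$ static bits & yes & word RAM, expected time\\\hline
\end{tabular}
\caption{Redundancy at $O(\log N/\log\log N)$ time per operation, for $w=\Theta(\log N)$.}
\label{tab}
\end{table}

\paragraph{Organizations}
Section~\ref{sec:folk} recalls the standard tree of counters in the form we need.
Section~\ref{sec:simple} gives the main construction in a simple setting, with $O(\log N)$ extra bits and no initialization.
Section~\ref{sec:general} removes both restrictions and proves Theorem~\ref{thm:main}.
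Three auxiliary tools, Lemmas~\ref{lem:circuit}--\ref{lem:sums}, are proved in the Appendix.

\section{Folklore Algorithm}\label{sec:folk}

Logarithms are binary, $[m]=\{0,\ldots,m-1\}$, and $1\pm\delta$ denotes a number in $[1-\delta,1+\delta]$.
We assume that $N$ is sufficiently large.
Let $L=\ceil{\log N}$ and $b=\floor{L^\alpha}$.
Let $R$ be the power of two in $[L^c,2L^c)$, and let $\eps=1/R$.
The constants $0<\alpha\le1/6$ and $c\ge20$ are fixed later.
\emph{Slow time} means time $O(L^{c_0})$ for an absolute constant $c_0$ that \emph{does not depend on $c$}.
Tables may have size $L^{O(c)}$.

\paragraph{The tree}
Each node covers a subarray of $\Z$.
Its \emph{size} $B$ is the length of this subarray, and its \emph{count} $s$ is the number of ones in it.
The root covers $\Z$.
An internal node has $b$ children, of which the first $j$ together cover its first $\floor{jB/b}$ bits.
Hence the sizes at depth $i$ are $\floor{N/b^i}$ and $\ceil{N/b^i}$.
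The leaves are at the largest depth $h$ with $\floor{N/b^h}\ge R^{10}$.
So $h=O(L/\log L)$, and leaves have size $L^{O(c)}$.
The \emph{type} of a node consists of its depth and size, and there are $O(h)$ types.

For an internal node, $B_j$ and $s_j$ denote the size and count of its $j$-th child.
We put $P_j=s_1+\cdots+s_j$ and $Q_j=\floor{jB/b}-P_j$.
Every operation other than $\op{init}$ follows one root-to-leaf path.
On the way, rank adds up values $P_j$, select searches among the $P_j$ or the $Q_j$, and write changes a suffix of each sequence by one.

\paragraph{Packed computation}
We use word parallelism through the following lemma.

\begin{lemma}\label{lem:circuit}
A constant-depth threshold circuit with at most $L^{1/3}$ inputs and wires can be evaluated on a packed input in constant time, using $O(L)$ precomputed bits.
\end{lemma}

Iterated addition, iterated multiplication, comparison and division have uniform constant-depth threshold circuits of polynomial size~\cite{HAB}.
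So any constant-depth composition of these operations on $b^{O(1)}$ numbers of $b^{O(1)}$ bits has size $b^{O(1)}$.
This includes the evaluation of polynomials.
We call such a composition a \emph{small circuit}.
Only finitely many kinds occur below, and their exponents are absolute because a number of $O(c\log L)$ bits has at most $b$ bits.
We fix $\alpha$ so that Lemma~\ref{lem:circuit} applies to all of them.

\paragraph{Internal nodes}
Following Dietz~\cite{Dietz}, we keep the quickly changing parts of the counters in one word.
We separate these parts by a random grid.
Choose a static value $\theta\in[R]$ uniformly, and round every integer $x$ to
\[
\bar x=R\floor{(x+\theta)/R}-\theta .
\]
Then $0\le x-\bar x<R$, and for fixed $x$ we have $\bar x\ne\overline{x+1}$ with probability $\eps$.

The \emph{index} of a node stores, for $1\le j<b$, the values $\bar P_j$ and the packed differences $P_j-\bar P_j$.
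It also stores a fusion node on the distinct values $\bar P_j$, and the range of $j$ that belongs to each value.
A fusion node~\cite{FW} holds up to $L^{1/6}$ keys of $O(L)$ bits in $O(L)$ bits each, is built deterministically in polynomial time, and ranks any integer among its keys in constant time.
The index stores the same data for the $Q_j$, for a total of $O(bL)$ bits.

The index returns any $P_j$ in constant time.
To count the $j$ with $P_j<m$, we rank $\bar m$ in the fusion node and use a small circuit to compare $m-\bar m$ with the differences of those $j$ for which $\bar P_j=\bar m$.

A write is \emph{quiet} if it changes none of $\bar s$, $\bar P_j$ and $\bar Q_j$ at any node of its path.
A fixed write is quiet with probability $1-O(hb\eps)$.
Small circuits test this, and update the packed differences, in constant time per node.
Any other write rebuilds the indexes on its path in slow time.

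\paragraph{Leaves}
For the leaves we use the tree of~\cite{LLYZ}, with a larger spill in order to lose less space.
A \emph{digit} is an element of $[\beta]$, where $\beta=2^{4L}$.

\begin{lemma}\label{lem:short}
Let $B\le L^{O(c)}$ and $\lambda_B(s)=\max\{0,\floor{\log_\beta\binom Bs}-1\}$.
Arrays of $B$ bits with count $s$ have an injective encoding by $\lambda_B(s)$ digits and a \emph{spill} in $[H_B(s)]$, where
\[
\tbinom Bs\le H_B(s)\,\beta^{\lambda_B(s)}\le(1+N^{-3})\tbinom Bs .
\]
Given $s$ and the spill, read, write, rank and select take $(\log B)^{O(1)}$ time.
The algorithms are deterministic and use tables computable in $(BL)^{O(1)}$ time.
\end{lemma}

With an index at every internal node, we already have the desired time bound.
However, the indexes repeat information held by the leaves, and they waste $N/\log^{O(1)}N$ bits.

\section{In-Place Rank and Select for a Simple Setting}\label{sec:simple}

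In this section we allow $O(\log N)$ extra bits and omit $\op{init}$.

Let $p_B(s)=2^{-B}\binom Bs$, which is $0$ unless $0\le s\le B$.
Let $\varphi(\cdot\,;\sigma^2)$ be the centered normal density of variance $\sigma^2$.
For $B\ge R^{10}$ and $|s-B/2|\le L^5\sqrt B$, Stirling's formula gives
\begin{equation}\label{eq:clt}
p_B(s)=\bigl(1+O(L^{20}/B)\bigr)\,\varphi(s-B/2;B/4),
\qquad
\frac{p_B(s+1)}{p_B(s)}=1+O(L^5/\sqrt B).
\end{equation}
We also need to compute such probabilities to high precision.

\begin{lemma}\label{lem:sums}
Given $1\le B,B'\le N$, integers $s,m$ and $t\ge L$, the numbers $p_B(s)$ and $\sum_{i<m}p_B(i)p_{B'}(s-i)$ can be computed with absolute error $2^{-t}$ in $t^{O(1)}$ time.
\end{lemma}

\paragraph{Invariants}
A node is \emph{far} if $|\bar s-B/2|>L^2\sqrt B$.
A leaf is \emph{wild} if it is far, and an internal node is \emph{wild} if it has a far or wild child.
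All other nodes are \emph{tame}.
Note that a tame internal node may be far.
Since $R\le\sqrt B$, Hoeffding's inequality gives $p_B(s)\le2^{-2L^4}$ at a far node.
At a tame node,
\begin{equation}\label{eq:tame}
|s-B/2|\le(L^2+1)\sqrt{bB},
\end{equation}
and hence $p_B(s)\ge2^{-4L^6}$ and $p_B(\bar s)=(1\pm\eps^3)p_B(s)$ by \eqref{eq:clt}.

Let $K=8L^7$.
For a node whose subtree has $n$ nodes, define
\[
A(s)=2^{K+n/N^2}p_B(s)<2^K .
\]
Let $C(s)$ be an integer in $[A(s)-2,A(s)]$, computed in slow time by a fixed algorithm based on Lemma~\ref{lem:sums}.
At a tame node put $C^-=\floor{(1-\eps^2)C(\bar s)}$.
This number depends only on the type and on $\bar s$, and
\begin{equation}\label{eq:C}
A(s)\ge2^{K/2},\qquad(1-2\eps^2)A(s)\le C^-\le C(s).
\end{equation}

We encode the tree from the bottom up.
Each node produces a \emph{record}, which is stored in memory, and a \emph{carry}, which is passed to its parent.
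The encoding is a function of $\Z$ and the static values, and it satisfies four invariants.
\begin{enumerate}
\item The record of a leaf has $B-K$ bits, and the record of an internal node has $(b-1)K$ bits.
\item The carry of a tame node lies in $[C(s)]$.
The \emph{state} of the node is \emph{low} if the carry is less than $C^-$, and \emph{high} otherwise.
\item The carry of a wild node of height $k$ has $K-L^4+kL^2$ bits.
Its state is \emph{wild}.
\item The state, count, carry and record of an internal node determine the states, counts and carries of its children.
For a leaf, they determine its subarray.
\end{enumerate}
An internal node has $b$ children, so the number of leaves is one more than $b-1$ times the number of internal nodes.
The records therefore occupy exactly $N-K$ bits.
We store the internal records in breadth-first order, followed by the leaf records, and each address is computed in constant time during a descent.
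The state, count and carry of the root are stored explicitly in $K+O(L)$ bits.

\paragraph{Wild internal nodes}
Consider a wild node of height $k\ge1$.
The carry of its first far or wild child fits in $K-L^4+(k-1)L^2$ bits, and each other carry fits in $K$ bits.
We concatenate the carries with these lengths.
The first $L^2$ bits of the record hold the index of Section~\ref{sec:folk}, the states of the children and the position of that first child, padded with zeros.
The rest of the record holds the first $(b-1)K-L^2$ bits of the concatenation.
The remaining $K-L^4+kL^2$ bits are the carry.

\paragraph{Encoding a tame node}
Tame leaves and tame internal nodes share one procedure.
Fix the type and the count $s$.
The input consists of a \emph{hot value} $x$ from an ordered set $X$, which operations need, and a \emph{cold value} $Y\in[W(x)]$, which they rarely need.
The output consists of the carry and a bit string of fixed length, called the \emph{code}.

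Each $x$ owns $G(x)\ge0$ \emph{fast} codes, denoted by $(x,g)$ for $g\in[G(x)]$.
Another $G_\bot$ codes are \emph{slow}, and any remaining codes are unused.
Put $G_*=G_\bot+\sum_xG(x)$.
We will choose these parameters so that the following conditions hold.
\begin{itemize}
\item[(a)] $C^-G(x)\le W(x)$ for all $x\in X$, $\ \sum_xW(x)\le C(s)G_*$, and $G_\bot\ge\eps G_*/2$.
\item[(b)] If $x$ is the hot value of an actual tame node, there is an integer $W^-(x)\le W(x)$ with $(1-2\eps)W^-(x)\le C^-G(x)\le W^-(x)$.
\end{itemize}
A pair of a carry in $[C(s)]$ and a fast or slow code is \emph{spare} unless the carry is low and the code is fast.
There are $U=C(s)G_*-C^-\sum_xG(x)$ spare pairs, and we order them by carry and then by code.
For each height we choose two independent random static values $r,r'$ of $L^8$ bits.
The procedure $\op{encode}(x,Y)$ is as follows.
\begin{enumerate}
\item If $Y<W^-(x)$, set $Y\leftarrow(Y+r)\bmod W^-(x)$.
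\item If $Y<C^-G(x)$, return the carry $Y\bmod C^-$ and the fast code $(x,\floor{Y/C^-})$.
\item Otherwise let $t=\sum_{x'<x}\bigl(W(x')-C^-G(x')\bigr)+Y-C^-G(x)$, and return the spare pair numbered $(t+r')\bmod U$.
\end{enumerate}

\begin{lemma}\label{lem:encode}
Under (a) and (b), $\op{encode}$ is injective.
For a fixed input, the carry is high with probability at most $5\eps$.
If the input satisfies $Y<W^-(x)$, then Step~3 is reached with probability at most $3\eps$.
Otherwise Step~3 is always reached.
\end{lemma}
\begin{proof}
Step~1 is a permutation for each $x$, and Steps~2 and~3 have disjoint outputs.
By (a), distinct inputs that reach Step~3 receive distinct numbers $t\in[U]$.
This proves injectivity.
All moduli are at most $2^{bK}\le2^{L^8-L}$, so the residues in Steps~1 and~3 are within statistical distance $2^{-L}$ of uniform.
The claims on Step~3 now follow from (b).
Among the $U\ge C^-G_\bot$ spare pairs, exactly $(C(s)-C^-)G_*$ have a high carry.
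By \eqref{eq:C} and (a), their share is at most $4\eps/(1-2\eps^2)$.
\end{proof}

\paragraph{Leaves}
We divide the record of a leaf into $\lambda^*=\floor{(B-K)/(4L)}-5$ \emph{slots} of one digit each and a \emph{head} of $\kappa\in[20L,24L)$ bits.
We encode the subarray by Lemma~\ref{lem:short}, number the digits from $0$, and extend them by zeros.
Define
\[
\lambda^\circ=\lambda_B(\bar s)-1\ \text{ for a tame leaf},\qquad
\lambda^\circ=\floor{(B-2L^4)/(4L)}\ \text{ for a wild leaf}.
\]
In both cases $0<\lambda^\circ-\lambda^*\le K$.
Let $\omega$ be a random static value of $L$ bits.
Digit $i<\lambda^*$ is normally stored in slot $i$.
However, for each $i<\lambda^\circ-\lambda^*$, slot $(\omega+i)\bmod\lambda^*$ is given to digit $\lambda^*+i$.
The digits displaced in this way are \emph{cold}.
Any fixed digit is cold with probability at most $2K/\lambda^*\le\eps$.

At a wild leaf, $\lambda_B(s)\le\lambda^\circ$.
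The head stores the spill, and the cold digits form the carry.
They take at most $K-2L^4+24L\le K-L^4$ bits, as required.

At a tame leaf, $\lambda^\circ\le\lambda_B(s)\le\lambda^\circ+2$.
The hot value consists of the spill and the digits numbered $\lambda^\circ,\ldots,\lambda_B(s)-1$.
It ranges over $X=[H]$, where $H=H_B(s)\beta^{\lambda_B(s)-\lambda^\circ}\le2\beta^3$.
The cold digits form the cold value, and $W(x)=W^-(x)=W:=\beta^{\lambda^\circ-\lambda^*}$.
The code is the head.
We put $G(x)=G:=\floor{(1-\eps)W/C^-}$, represent $(x,g)$ by the integer $gH+x$, and declare all heads from $GH$ on to be slow.

By Lemma~\ref{lem:short}, $HW$ lies between $2^{K+\kappa}p_B(s)$ and $1+N^{-3}$ times this number.
With \eqref{eq:C}, this gives $HW\le C(s)2^\kappa$, $\ G\ge\beta$, and $GH=(1-\eps+O(\eps^2))2^\kappa$.
Conditions (a) and (b) follow, with $G_*=2^\kappa$.
We tabulate $\lambda^\circ$, $H$ and $G$ for all counts.
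Note that $\lambda^\circ$, $W$ and $G$ depend on $s$ only through $\bar s$.

\paragraph{A constant-time sampler}
Fix the type of an internal node.
Let $\sigma^2=B/(4b)$, and let $M$ be the power of two for which $\rho=\sigma/M$ lies in $[R^3,2R^3)$.
Since $\sigma\ge R^5/2$, $R$ divides $M$.
For $1\le j<b$ put
\[
a_j=\frac{b-j}{b-j+1},\qquad\gamma_j(t)=\varphi(t;a_j\rho^2).
\]
Let $E$ be the power of two in $[L^3\rho,2L^3\rho)$, and let $\calE=\{-E,\ldots,E-1\}^{b-1}$.
A \emph{seed} is a string of $S=(b-1)(K-\log M)$ bits.
To \emph{rank} an element of an ordered set is to compute its position, and to \emph{unrank} is the inverse task.

\begin{lemma}\label{lem:sampler}
The seeds can be partitioned into $G(e)$ seeds of each $e\in\calE$, at least $\eps2^{S-1}$ slow seeds, and at most $N^{-3}2^S$ unused seeds, with the following properties.
\begin{itemize}
\item[(i)] $G(e)=(1-\eps)(1\pm\eps^2)\,2^S\prod_j\gamma_j(e_j)$ for every $e\in\calE$.
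\item[(ii)] Given a seed that is not unused, we can find its $e$, or report that it is slow, in constant time.
\item[(iii)] $G(e)$ is a linear combination of three products of the form $\prod_jf_j(e_j)$, with tabulated functions $f_j$.
The seeds of any $e$, and the slow seeds, can be ranked and unranked in slow time.
\end{itemize}
\end{lemma}
\begin{proof}
Let $E_0=\ceil{b\rho}$, and call $e$ \emph{central} if $|e_j|\le E_0$ for all $j$.
The first $\log R$ bits of the seed choose between two methods.

\emph{If these bits are not all zero}, we sample a central vector by inverting distribution functions.
We use integer thresholds $T_j(t)$ for $-E_0\le t\le E_0+1$, with $T_j(-E_0)=0$, $\ T_j(E_0+1)=2^{b^3}$, and
\[
\Bigl|\,T_j(t)-2^{b^3}\int_{-E_0-1/2}^{t-1/2}\gamma_j\Big/\int_{-E_0-1/2}^{E_0+1/2}\gamma_j\,\Bigr|\le2 .
\]
The exponent in $\gamma_j$ has absolute value at most $(b+1)^2$ on this range.
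So the inner thresholds can be obtained by rounding the values of a Taylor polynomial of degree $O(b^3)$ with coefficients of $O(b^4)$ bits, and a small circuit computes them.
Put $f_j(t)=2^{-b^3}(T_j(t+1)-T_j(t))$ for $|t|\le E_0$, and $f_j(t)=0$ otherwise.
For $|t|\le E_0$ we have $\gamma_j(t)\ge2^{-2b^2}$, and therefore $f_j(t)=(1+O(b/\rho))\gamma_j(t)$.
In particular, the thresholds increase.

The next bits of the seed form integers $z_1,\ldots,z_{b-1}\in[2^{b^3}]$, and the other bits are ignored.
The seed belongs to the vector $e$ with $T_j(e_j)\le z_j<T_j(e_j+1)$ for all $j$.
We find all $e_j$ by simultaneous $b$-ary search.
This takes $O(\log E_0/\log b)=O(1)$ rounds, each of which is a small circuit.
The method gives $(1-\eps)2^S\prod_jf_j(e_j)$ seeds to $e$.

\emph{If the first $\log R$ bits are zero}, we use rejection sampling.
The next $(b-1)\log(2E)$ bits spell a vector $e\in\calE$, and the last $V\ge(b-1)K/2$ bits form an integer $z$.
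For $|t|\le E$, a small circuit computes a floating-point number $q_j(t)=\mu2^{-\nu}=(1\pm\eps^3)\gamma_j(t)$ with integers $\mu<2^b$ and $\nu=O(L^6)$.
It evaluates the quadratic polynomial $-\log\gamma_j(t)$ to $b$ fractional bits, splits off the integer part, and exponentiates the fractional part by a Taylor polynomial.
Put $\tau(e)=0$ for central $e$, and otherwise
\[
\tau(e)=(R-1)(2E)^{b-1}2^V\prod_jq_j(e_j)=(1-\eps)2^S\prod_jq_j(e_j).
\]
This is an integer because $V$ exceeds the sum of the exponents $\nu$.
Every factor $2Eq_j(e_j)$ is $O(L^3)$, and for noncentral $e$ one of them is $O(L^3\exp(-b^2/2))$.
Since $b$ grows faster than $\log L$, we get $\tau(e)\le2^V/4$.

The seed belongs to $e$ if $z<\tau(e)$.
It is slow if $z\ge\tau(e)+2^{V-3L}$, and it is unused otherwise.
This gives the stated numbers of slow and unused seeds.
A seed that is not unused belongs to $e$ exactly when $\floor{z/2^{V-3L}}\le\floor{\tau(e)/2^{V-3L}}$.
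The left side consists of $3L$ bits of the seed.
For the right side, a small circuit computes the mantissa and exponent of $\tau(e)$, and one shift finishes the job.
This proves (ii).

Let $q'_j(t)=q_j(t)$ for $|t|\le E_0$, and $q'_j(t)=0$ otherwise.
Then
\[
G(e)=(1-\eps)2^S\Bigl(\prod_jf_j(e_j)+\prod_jq_j(e_j)-\prod_jq'_j(e_j)\Bigr),
\]
and (i) holds because the total relative error is $O(b^2\eps^3)$.
We tabulate the prefix sums of all $f_j,q_j,q'_j$.
In lexicographic order,
\begin{equation}\label{eq:lex}
\sum_{e'<e}\prod_jf_j(e'_j)=\sum_j\Bigl(\prod_{i<j}f_i(e_i)\Bigr)\Bigl(\sum_{t<e_j}f_j(t)\Bigr)\prod_{i>j}\sum_tf_i(t),
\end{equation}
and likewise for $q$ and $q'$.
So the prefix sums of $\tau$ take slow time.
They rank the slow seeds in the order of $(e,z)$, and binary search unranks them.
The seeds of a fixed $e$ form a product of intervals and are ranked in mixed radix.
\end{proof}

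\paragraph{Tame internal nodes}
The hot value is $x=(P_1,\ldots,P_{b-1})$.
It ranges over $X=[N+1]^{b-1}$ in lexicographic order.
For any integer vector $x$ we put $P_0=0$, $P_b=s$ and $s_j=P_j-P_{j-1}$.
We change coordinates by
\begin{equation}\label{eq:coord}
P_j=o_j+M\floor{D_j}+u_j,\qquad u_j\in[M],\qquad D_j=\sum_{i\le j}\frac{b-j}{b-i}\,e_i,
\end{equation}
where $o_j=\overline{\floor{j\bar s/b}}$.
The coefficient of $e_j$ in $D_j$ is $1$, so the integers $(e_j,u_j)$ are determined one after another, and $x\mapsto(e,u)$ is a bijection.
For a random subarray with count $s$, the new coordinates are almost independent.

\begin{lemma}\label{lem:gauss}
Let $s$ satisfy \eqref{eq:tame}.
Every $(e,u)$ with $e\in\calE$ corresponds to some $x\in X$, and
\[
\prod_{j=1}^bp_{B_j}(s_j)=(1\pm\eps^2)\,p_B(s)\,M^{-(b-1)}\prod_{j=1}^{b-1}\gamma_j(e_j).
\]
The hot value of every tame node has $e\in\calE$.
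\end{lemma}
\begin{proof}
Put $\xi_j=P_j-js/b$.
Since $o_j=js/b+O(R)$, we have $\xi_j=M(D_j+O(1))$.
Also $D_j-a_jD_{j-1}=e_j$, so
\begin{equation}\label{eq:xi}
\xi_j-a_j\xi_{j-1}=M(e_j+O(1)).
\end{equation}
At a tame node no child is far.
Thus $\xi_j=O(bL^2\sigma)$ and $e_j=O(bL^2\rho)$, which gives $e\in\calE$.

Conversely, if $e\in\calE$, then $\xi_j=O(bL^3\sigma)$ and $|s_j-B_j/2|\le L^5\sqrt{B_j}$.
So $x\in X$, and \eqref{eq:clt} applies to every child.
As $|B_j-B/b|<1$, it gives $p_{B_j}(s_j)=(1+O(\eps^4))\varphi(s_j-B/(2b);\sigma^2)$.
Conditioning independent normal variables on their sum, and then revealing them one at a time, yields the identity
\[
\prod_{j=1}^b\varphi\bigl(s_j-\tfrac B{2b};\sigma^2\bigr)=\varphi\bigl(s-\tfrac B2;\tfrac B4\bigr)\prod_{j=1}^{b-1}\varphi(\xi_j-a_j\xi_{j-1};a_j\sigma^2).
\]
The first factor on the right is $(1+O(\eps^4))p_B(s)$ by \eqref{eq:clt}.
By \eqref{eq:xi}, the $j$-th factor of the product on the right is $(1+O(E/\rho^2))\gamma_j(e_j)/M$.
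The total relative error is $O(bL^3\eps^3)$, which is less than $\eps^2$.
\end{proof}

The code is the whole record, and it consists of $u_1,\ldots,u_{b-1}$ and a seed.
The fast codes of $x$ combine its $u$ with a seed of its $e$.
Thus $G(x)=G(e)$ if $e\in\calE$, and $G(x)=0$ otherwise.
A code is slow if its seed is slow.
Hence $G_*\ge(1-N^{-3})2^{(b-1)K}$ and $G_\bot\ge\eps G_*/2$.

The lowest $\log R$ bits of $u_j$ equal $P_j-\bar P_j$, and we pack these bits together for all $j$.
The other bits of $u$, and the vector $e$, depend only on $\bar s$ and the $\bar P_j$.
Given $s$ and a fast code, we obtain any $P_j$ in constant time from Lemma~\ref{lem:sampler}(ii), a small circuit for $\floor{D_j}$, and \eqref{eq:coord}.

We write $A_j,C_j,C_j^-$ for the parameters of the $j$-th child.
The cold value $Y$ numbers the tuple of the children's carries in $\prod_j[C_j(s_j)]$.
The tuples in which all carries are low come first, in mixed radix with radices $C_j^-$, and we put $W^-(x)=\prod_jC_j^-$.
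The other tuples follow, grouped by their first high carry and in mixed radix within each group.

The bound $W(x)$ needs computable prefix sums.
Let
\[
F(x)=\sum_{x'<x}\prod_jA_j(s'_j).
\]
Group the $x'$ by the first coordinate $j$ in which they differ from $x$, and sum over the later coordinates by Vandermonde's identity.
This gives
\[
F(x)=2^{bK+(n-1)/N^2}\sum_{j<b}\ \prod_{i<j}p_{B_i}(s_i)\sum_{t<s_j}p_{B_j}(t)\,p_{B_{j+1}+\cdots+B_b}(s-P_{j-1}-t).
\]
By Lemma~\ref{lem:sums}, a fixed algorithm computes an integer $\tilde F(x)$ within $1$ of $F(x)$ in slow time.
Put $W(x)=\tilde F(x^+)-\tilde F(x)+2$, where $x^+$ is the successor of $x$.
For the last $x$, we let $F(x^+)$ be the sum over all of $X$, which equals $2^{(b-1)K-1/N^2}A(s)$.
The prefix sums of $W$ telescope, and $W(x)\ge\prod_jA_j(s_j)$, so $Y\in[W(x)]$.

We now check the rest of (a) and (b).
Since $A(s)\ge2^{K/2}$,
\[
\sum_xW(x)\le2^{(b-1)K-1/N^2}A(s)+4(N+1)^{b-1}\le(1-N^{-3})2^{(b-1)K}(A(s)-2)\le C(s)G_* .
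\]
For $e\in\calE$, Lemma~\ref{lem:sampler}(i), Lemma~\ref{lem:gauss} and \eqref{eq:C} give
\[
C^-G(x)=\bigl(1-\eps+O(\eps^2)\bigr)\prod_jA_j(s_j)\le W(x).
\]
At an actual tame node, $e\in\calE$ and $W^-(x)=(1-O(b\eps^2))\prod_jA_j(s_j)$.
As $b\eps=o(1)$, condition (b) follows.

The lexicographic order of $x$ is that of $(Me_j+u_j)_j$.
So the prefix sums of $G(x)$ take slow time, by Lemma~\ref{lem:sampler}(iii) and \eqref{eq:lex} with each value of $e_j$ repeated $M$ times.
We order the fast codes by $(x,g)$, followed by the slow codes by $u$ and seed.
Spare pairs can then be ranked and unranked in slow time.
The hot value is recovered from the number $t$ of Step~3 by a binary search of $O(bL)$ steps.
Hence $\op{encode}$ and its inverse take slow time.
The same is immediate at tame leaves.
This establishes all four invariants.

\paragraph{Operations}
The \emph{slow execution} of an operation starts from the state, count and carry of the root and inverts the encoding along its path.
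At the leaf it recovers the hot value (the spill, if the leaf is wild) and the cold digits, and applies Lemma~\ref{lem:short}.
A write then encodes the path again from the bottom up.
In the leaf it rewrites only the head, the at most $K$ slots starting at $\omega\bmod\lambda^*$, and the digits changed by Lemma~\ref{lem:short}.
It never scans the whole leaf, so the execution takes slow time.

The \emph{fast execution} descends with only the state and count of the current node.
\begin{itemize}
\item The node is high, or it is low and its code is slow.\\
We abort. This happens exactly when $\op{encode}$ reached Step~3 at the node.
\item The node is internal and wild.\\
Its record gives the next child, with its count and state.
\item The node is internal and low, and its code is fast.\\
By Lemma~\ref{lem:encode}, its cold value is less than $W^-(x)$, so all children are low.
Each $P_j$ is available in constant time.
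No child is far, so $P_j$ and $Q_j$ are within $B/(8b)$ of $jB/(2b)$.
Thus the $m$-th one or zero lies in a child whose number is within $1$ of $\ceil{2bm/B}$, and select also takes constant time at this node.
\item The node is a leaf that is wild, or low with a fast code.\\
We decode the head and apply Lemma~\ref{lem:short}, aborting if it accesses a cold digit.
\end{itemize}
A write also aborts if it is not quiet, and it changes nothing until all tests have passed.
It then stores the changed digits and the new head.
For a tame leaf the new head is $(x',g)$, where $x'$ is the new hot value and $g$ is unchanged.
Finally, it updates the packed differences along the path and the count of the root.
A fast execution takes $O(h)+(\log L)^{O(1)}=O(L/\log L)$ time.
After an abort we run the slow execution.

\begin{lemma}\label{lem:fast}
A fast write that does not abort produces exactly the encoding of the new array.
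For any fixed array and operation, the fast execution aborts with probability $O(L^2\eps)$.
\end{lemma}
\begin{proof}
A quiet write does not change which nodes are far or wild.
We show from the bottom up that no carry changes.
At the leaf, $\lambda^\circ$ and the cold digits are unchanged.
At an internal node, the carries of the children are unchanged by induction, and so are their states.
This settles wild nodes, whose records change only in the places that we update.

At a tame node, $\op{encode}$ had returned in Step~2.
The numbers $C^-$, $W^-(x)$ and $G(x)$, and the radices $C_j^-$, depend only on rounded values, so they are unchanged.
Therefore $Y$ is unchanged as well, and $\op{encode}$ again returns in Step~2 with the same carry and the same $g$.
At an internal node, $e$ and hence the seed stay the same, and only the packed differences change.

For the probability bound, note that the path and the digits accessed by Lemma~\ref{lem:short} do not depend on the random values.
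The input of $\op{encode}$ at a node is determined by the array, $\theta$, $\omega$ and the values $r,r'$ of smaller heights.
Lemma~\ref{lem:encode} thus applies after conditioning on these.
Each child of a tame node is high with probability at most $5\eps$, so a tame node reaches Step~3 with probability at most $(5b+3)\eps$.
A cold digit is accessed with probability at most $(\log L)^{O(1)}\eps$, and a write fails to be quiet with probability $O(hb\eps)$.
A union bound over the path gives $O(L^2\eps)$.
\end{proof}

The expected time of an operation is therefore $O(L/\log L+L^{2-c}L^{c_0})$.
Since $c_0$ does not depend on $c$, we may choose $c=\max\{20,c_0+2\}$.
All four operations then take $O(\log N/\log\log N)$ expected time, in $N+O(\log N)$ bits.

\section{In-Place Rank and Select for a General Setting}\label{sec:general}

It remains to fit the data of the root into $K+1$ bits, and to support $\op{init}$ without a second extra bit.

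\paragraph{One extra bit}
Let $M$ be the parameter of the root's type.
We split the $K+1$ bits into a \emph{top field} of $L$ bits, a field of $J=K+1-L-\log M$ bits, and a field of $\log M$ bits.
Group the counts into cells by the value $i=\floor{(s+\theta)/M}$.
Only $L^{O(c)}$ cells contain a count satisfying \eqref{eq:tame}, and we consider only these.
Let $\hat C_i$ be the maximum of $C(s)$ over cell $i$.
By \eqref{eq:clt}, $p_N$ varies by a factor $1+O(L^5/\rho)$ within a cell, so
\[
\sum_iM\hat C_i\le(1+o(1))2^K .
\]

A tame root with carry $y$ belongs to the class $(i,\mathrm{low})$ or $(i,\mathrm{high})$.
Its \emph{payload} is $y<\hat C_i$ in the first case, and $y-C^-<\eps\hat C_i$ in the second.
We give these classes $\ceil{\hat C_i/2^J}$ and $\ceil{\eps\hat C_i/2^J}$ consecutive values of the top field, respectively.
The first two fields then encode the class and the payload, and the third stores $(s+\theta)\bmod M$.
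The number of top values used is at most
\[
(1+o(1))2^{K-\log M-J}+L^{O(c)}=\bigl(\tfrac12+o(1)\bigr)2^L .
\]
One more top value marks a wild root, whose count and carry fit explicitly in the other $K+1-L$ bits.

A binary search in a table finds the class, and hence the state and count, in $O(\log L)$ time.
A fast write changes only the third field, or the explicit count of a wild root.
The structure now occupies $N+1$ bits, and some values of the top field are still free.

\paragraph{Initialization}
We use the following properties of the initializable array of Katoh and Goto~\cite[Section~4]{KG}.
It groups its entries into blocks of four and supports read, write and initialization in constant worst-case time.
It can tell in constant time whether a block has been written since the last initialization.
Its only extra bit is a flag that says whether all blocks have been written.
If so, the entries are stored verbatim.
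If not, the initial value and a block counter occupy two spare entries inside the array.

We keep all of our memory except the top field in such an array, with entries of $2L$ bits.
Fewer than $8L$ bits are left over, and they are stored and initialized directly.
The block counter needs only half of its entry.
While some block is unwritten, we move the contents of the top field to the other half and put a reserved free value in the top field.
The top field then determines the flag, which need not be stored.

Consider the encoding of the array in which every bit is $v$.
All nodes are wild, and all spills, digits and carries are zero.
Apart from the top field and the count of the root, nonzero bits occur only among the first $L^2$ bits of internal records.
These bits depend only on $v$ and the type of the node, and we tabulate them.

To perform $\op{init}(v)$, we initialize the underlying array with $v$ and write the top field and count of the root.
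From then on, an unwritten block is read as zero outside the internal records, and as its tabulated contents inside them.
Before a block is first modified, these contents are written to it.
Since $8L$ divides $K$, no block straddles the boundary of an internal record, and we know the type of a node whenever we access its record.
So $\op{init}$ and every memory access take constant worst-case time.

The static values are $\theta$, $\omega$, the values $r,r'$ of each height, the tables for the leaves and the root, and the circuits and sampler tables of the $O(h)$ types.
All of them are produced in $\log^{O(1)}N$ time.
An operation makes at most one fast and one slow execution, which bounds its worst-case time and scratch space by $\log^{O(1)}N$.
This completes the proof of Theorem~\ref{thm:main}.

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
We use standard multiplication tricks, as in~\cite{FW}.
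Arrange the circuit in $O(1)$ layers of $g=O(L^{1/3})$ values each.
A layer of negations is one exclusive or.
In any other layer, output $i$ tests whether $\sum_ka_{ik}x_k\ge t_i$, where $a_{ik}\in\{0,1\}$ and $0\le t_i\le g+1$.

Multiply the packed input by $\sum_{k<g}2^{kg}$ and apply a mask to obtain $\sum_kx_k2^{k(g+1)}$.
Multiply this by $\sum_{i,k}a_{ik}2^{(2gi+g-1-k)(g+1)}$.
Viewed as fields of $g+1$ bits, the product has no field larger than $g$, and field $2gi+g-1$ equals $\sum_ka_{ik}x_k$.
Adding $2^g-t_i$ to that field, for all $i$ at once, puts output $i$ in its top bit.
After a mask and a shift, output $i$ is at position $iq$, where $q=2g(g+1)$.
Reduction modulo $2^{q-1}-1$ moves it to position $i$.
All numbers have $O(g^3)=O(L)$ bits.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
We use the two-way adapters of~\cite[Section~2.2]{LLYZ}.
These are bijections from the disjoint union of $[\lambda_1]$ and $[\lambda_2]$ to $[\lambda_1+\lambda_2]$, one for each pair $\lambda_1,\lambda_2\le B$.
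They are computable in $B^{O(1)}$ time, and changing $\lambda_1$ or $\lambda_2$ by one changes the images of $O(\log B)$ elements.
We tabulate them, their inverses and these changes.

For $B=1$ there are no digits, and $H_1(s)=1$.
Otherwise encode the two halves recursively, with counts $s_1,s_2$, numbers of digits $\lambda_1,\lambda_2$, and spills $x_1\in[H_1]$, $x_2\in[H_2]$.
The product of their binomial coefficients is at most $\binom Bs$, so $t=\lambda_B(s)-\lambda_1-\lambda_2\ge0$.
The adapter places the digits of the halves in the first $\lambda_1+\lambda_2$ positions.
With $x=x_1H_2+x_2$, the last $t$ positions hold $x\bmod\beta^t$, least significant digit first.
Each possible $s_1$ is given its own interval of $\ceil{H_1H_2/\beta^t}$ spill values, and the offset of the spill in this interval is $\floor{x/\beta^t}$.
We let $H_B(s)$ be the total length of the intervals.

The encoding is injective, which gives the lower bound.
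If $\lambda_B(s)=0$, the ceilings lose nothing.
Otherwise they increase $H_B(s)\beta^{\lambda_B(s)}$ by at most $(B+1)\beta^{\lambda_B(s)}\le(B+1)\binom Bs/\beta$.
Induction and Vandermonde's identity give
\[
H_B(s)\beta^{\lambda_B(s)}\le\bigl(1+(B+1)/\beta\bigr)^{B-1}\tbinom Bs\le(1+N^{-3})\tbinom Bs .
\]
In particular $H_B(s)<2\beta^2$, so only the first five of the last $t$ digits can be nonzero.

To descend one level, we find $s_1$ by binary search among the tabulated intervals and read at most five digits.
Each digit is located through $O(\log B)$ adapters.
This gives the counts along any path, and thus answers the queries.
A write changes the number of digits by at most one at each node of its path, since adjacent binomial coefficients differ by a factor of at most $B<\beta$.
If $d$ digit positions change in a half, then $d+O(\log B)$ positions change in its parent.
So $O(\log^2B)$ positions change in total.
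We compute their new values and the new spill from the bottom up, reading only the old encoding, and then store them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sums}]
Choose an odd integer $Q\in[10t\sqrt B,12t\sqrt B]$, and let $\zeta=\exp(2\pi\sqrt{-1}/Q)$.
Fourier inversion gives
\[
\sum_kp_B(i+kQ)=\frac1Q\sum_{|f|<Q/2}\Bigl(\frac{1+\zeta^f}2\Bigr)^B\zeta^{-fi}.
\]
By Hoeffding's inequality, the mass of $p_B$ outside the window $|i-B/2|<Q/2$ is at most $2\exp(-50t^2)$.
For $i$ in the window, this also bounds the terms with $k\ne0$.
The $f$-th summand on the right has modulus $|\cos(\pi f/Q)|^B\le\exp(-f^2/(30t^2))$, so dropping all $|f|>20t^2$ costs at most $\exp(-13t^2)$.
Thus, up to an error of $2\exp(-13t^2)$, the function $p_B$ vanishes outside the window and is a sum of $O(t^2)$ exponentials in $i$ inside it.

Do the same for $p_{B'}$, and restrict $i$ to the interval on which $i<m$ and both arguments lie in their windows and supports.
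The required sum becomes a combination of $O(t^4)$ geometric series, each with at most $N+1$ terms and a ratio of modulus one.
Each power and each series is evaluated by repeated doubling, with $O(L)$ additions and multiplications.
Rounding errors grow by a factor $(Nt)^{O(1)}$, so $O(t)$ bits of precision suffice.
\end{proof}

\end{document}
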